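\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{clly}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hup}{\overline{h}_{\mathrm{per}}}
\newcommand{\hlow}{\underline{h}_{\mathrm{per}}}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\title{Dynamics of smooth maps of the sphere: Entropy of periodic orbits.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $C^1$ map of the sphere of degree $d$, $|d|>1$, has entropy at least $\log|d|$, and its periodic points are now known to grow at least at that rate.
We prove that, for $C^\infty$ maps, both bounds come from the same orbits: the periodic orbits that can be told apart at a small fixed scale already grow at the rate $\log|d|$.
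It follows that the entropy of a $C^\infty$ branched covering of the sphere equals the growth rate of its separated periodic orbits. This extends a theorem of Katok to maps that need not have any hyperbolic measure of positive entropy.
\end{abstract}
\maketitle

\section{Introduction.}

Let $S^2$ be the unit sphere of $\R^3$ and let $f:S^2\to S^2$ be a continuous map of degree $d$. Unless otherwise stated, $|d|>1$. The topological entropy $\htop(f)$ is the growth rate of the number of orbit segments that can be distinguished at a small fixed scale. We ask how much of this growth remains when only periodic orbits are allowed.

\begin{defi}
\label{hper}
A set is $(n,\epsilon)$-separated if for any two distinct points $x,y$ in it there is $0\leq j<n$ with $|f^j(x)-f^j(y)|>\epsilon$. Let $p_n(f,\epsilon)$ be the largest cardinality of an $(n,\epsilon)$-separated subset of $\Fix(f^n)$. The lower and upper periodic entropies of $f$ are
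$$
\hlow(f)=\lim_{\epsilon\to0}\liminf_{n\to\infty}\frac{\log p_n(f,\epsilon)}{n},\qquad
\hup(f)=\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac{\log p_n(f,\epsilon)}{n}.
$$
\end{defi}

Both numbers are invariants of conjugacy, and neither exceeds the entropy of $f$ on the closure of the set $\Per(f)$ of periodic points.

For diffeomorphisms the answer is due to Katok \cite{kat}: a $C^{1+\alpha}$ surface diffeomorphism with positive entropy satisfies $\hup=\htop$. The reason is that its ergodic measures of positive entropy are hyperbolic. This reason disappears with invertibility. The covering $(x,y)\mapsto(2x,y+\alpha)$ of the torus, with $\alpha$ irrational, has entropy $\log 2$, a zero Lyapunov exponent, and no periodic points.

On the annulus, topology can replace hyperbolicity. Iglesias, Portela, Rovella and Xavier \cite{iprx} showed that a degree $d$ map of the closed annulus is semiconjugate to $z^d$ on the circle. Periodic points lying over different periodic points of $z^d$ are then separated. They also showed that the semiconjugacy can fail to exist for coverings of the open annulus. The sphere is simply connected, so there is no such model to compare with.

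Two lower bounds are known for $C^1$ maps of the sphere. Misiurewicz and Przytycki \cite{mp} proved that $\htop(f)\geq\log|d|$. Shub's conjecture that $\#\Fix(f^n)$ grows at least at the rate $\log|d|$ (see \cite{ss}, \cite{ps} and the survey \cite{xav}) was recently proved by Myszkowski \cite{my}. Neither statement implies the other. The number of periodic points is not controlled by the entropy: it can grow arbitrarily fast \cite{kal}, and a single arc of fixed points makes it infinite for every $n$. So the count does not say whether the periodic points spread over a set of positive entropy or gather around a few orbits.

This leaves three questions about a $C^\infty$ map $f$ of the sphere.

\begin{enumerate}
\item
Is $\hlow(f)\geq\log|d|$?
\item
If $f$ is a branched covering, is $\hup(f)=\htop(f)$?
\item
Does this equality hold for every $f$?
\end{enumerate}

The first two have a positive answer, given in Sections \ref{separation} and \ref{coverings}. The third has a negative one (Example 2). Our results are the following.

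\smallskip
\noindent
Every $C^\infty$ map of the sphere satisfies $\hlow(f)\geq\log|d|$. Nothing is assumed about its critical set, its Lyapunov exponents, or the finiteness of $\Fix(f^n)$. For $C^r$ maps the inequality holds with an error of order $1/r$ (Theorem \ref{main}).

\smallskip
\noindent
For a $C^\infty$ map, the closure of the periodic points has entropy at least $\log|d|$ (Corollary \ref{closure}), and every large integer without small prime factors is a least period (Corollary \ref{periods}).

\smallskip
\noindent
Every $C^\infty$ branched covering of the sphere satisfies $\hup(f)=\htop(f)$, and has a measure of maximal entropy that is a limit of averages over periodic orbits (Theorem \ref{katok}).

\smallskip
The proof uses two known tools. One is Myszkowski's inequality for intersecting spheres in $S^2\times S^2$, which rests on work of Gilmer \cite{gil}. The other is Yomdin's reparametrization of Bowen balls \cite{yom}. The closest earlier uses of the second tool are by Burguet \cite{bur} and by Luo, Ma and Yang \cite{lmy}, who proved that a Bowen ball contains few periodic points with exponents bounded away from zero. We borrow from \cite{lmy} the idea of covering the fixed points by connected sets on which the displacement is very small.

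No such bound holds for degenerate periodic points, and they may be the only ones that matter. Nor can they be made nondegenerate by perturbing the whole map, since this may create periodic points far from those of $f$. The new step is Proposition \ref{merge}. It merges or cancels the fixed points of $f^n$ inside each connected set, without creating any elsewhere, by precomposing $f^n$ with a map close to the identity. The result is still a composition, so Myszkowski's inequality applies to it.

\section{Counting the fixed points of a composition.}

In the first subsection we recall why a composition of maps of large degree has many fixed points. In the second we show how to get rid of fixed points while keeping the form of a composition.

\subsection{The intersection argument.}

We write classes in $H_2(S^2\times S^2,\Z)$ as pairs of integers, so that $(a,b)\cdot(a,b)=2ab$. The next statement is the case $s=1$ of \cite[Proposition 3.4]{my}.

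\begin{prop}[Myszkowski]
\label{spheres}
Consider finitely many oriented $C^1$ embedded spheres in $S^2\times S^2$, with connected union, finite pairwise intersections and no triple points. Assume that the sum $Z$ of their classes is divisible by a prime $q\geq5$, and that some class is nonzero modulo $q$. Then there are at least $|Z\cdot Z|/q^2$ intersection points.
\end{prop}

The following lemma is the argument of \cite[Theorem 5.2]{my}, with an extra map $h$ inserted.

\begin{lemma}
\label{many}
Let $f$ be of class $C^1$. There exist $b>0$ and $n_0$ such that, for every $n\geq n_0$ and every $C^1$ map $h:S^2\to S^2$ of degree one, $f^n\circ h$ has at least $b|d|^n$ fixed points.
\end{lemma}
\begin{proof}
Fix a prime $q\geq5$ not dividing $d$. For $n\geq q$ write $f^n\circ h=A\circ B$, where $A=f^{q-1}$ and $B=f^{n-q+1}\circ h$. The degrees are $\alpha=d^{q-1}\equiv1 \pmod q$ and $\beta=d^{n-q+1}$. We may assume that $\Fix(A\circ B)$ is finite. It is nonempty, since the Lefschetz number is $1+d^n$.

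The spheres $\{(x,B(x))\}$ and $\{(A(y),y)\}$ have classes $(1,\beta)$ and $(\alpha,1)$, and their common points correspond to the fixed points of $A\circ B$. Reverse the orientation of the second sphere. Near a regular value of $A$ there is an open set $U$ whose points all have the same finite number $m$ of preimages under $A$. Choose $0\leq k<q$ with $q\mid\beta-1+k$, and add $k$ spheres $\{x_i\}\times S^2$, where the $x_i$ are distinct points of $U\setminus\Fix(A\circ B)$. This adds $k(m+1)$ intersection points and no triple point. The total class is $Z=(1-\alpha,\beta-1+k)$, so Proposition \ref{spheres} gives
$$
\#\Fix(A\circ B)\geq \frac{2}{q^2}(\alpha-1)(|\beta|-q)-q(m+1).
$$
As $q$, $\alpha$ and $m$ depend only on $f$, the lemma follows.
\end{proof}

\subsection{The merging argument.}
\label{merging}

In this subsection $W$ is an open subset of $\R^2$ and $F:W\to\R^2$ is a $C^4$ map. We fix $\Lambda\geq2$ larger than the supremum on $W$ of the norms of $DF$, $D^2F$ and $D^3F$, and put
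$$
v=F-\id,\qquad J=\det DF,\qquad \Delta=\det(DF-\id),\qquad \tau=\tfrac1{100},\qquad \eta=\Lambda^{-K}.
$$
Here $K$ is a large absolute constant. We write $O^*(t)$ for a quantity of size at most $\Lambda^{c}t$, where $c$ is an absolute constant that does not depend on $K$. For a fixed $\theta>0$, a term $O^*(\eta^\theta)$ is therefore as small as we wish once $K$ is large. Only finitely many conditions of this kind will be imposed on $K$.

\begin{defi}
\label{cluster}
A cluster is a compact connected set $S$ whose closed $\Lambda^{-1}$-neighborhood lies in $W$, on which $|v|<\eta$, and on the whole of which one of the following conditions holds:
\begin{enumerate}
\item[(a)] $|J|>\tau$;
\item[(b)] $|\Delta|>\tau$;
\item[(c)] $|J|<3\tau$ and $|\Delta|<3\tau$.
\end{enumerate}
We choose one such condition for each cluster and call it the type of the cluster.
\end{defi}

Each type needs its own treatment. The second is the easiest; compare \cite[Lemma 3.2]{lmy}.

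\begin{lemma}
\label{typeb}
A cluster of type {\rm(b)} contains at most one fixed point of $F$.
\end{lemma}
\begin{proof}
Let $p$ be a fixed point in the cluster $S$. Since $|\det Dv(p)|>\tau$, the inverse of $Dv(p)$ is $O^*(1)$. By Taylor's formula, $|x-p|=O^*(|v(x)|)$ whenever $|x-p|\leq\eta^{1/2}$. Hence $p$ is the only zero of $v$ in this disc, and $|v|>\eta$ on its boundary. Being connected, $S$ lies inside the disc.
\end{proof}

On a cluster of type (c) the eigenvalues of $DF$ are close to $0$ and $1$. We will see that the fixed points then lie on a curve, along which they can be cancelled.

\begin{lemma}
\label{typec}
Assume that $F$ has finitely many fixed points, and let $S_1,\ldots,S_m$ be clusters of type {\rm(c)}. There is a $C^1$ map $w:\R^2\to\R^2$, with compact support in $W$, such that:
\begin{enumerate}
\item
$|w|=O^*(\eta)$ and $\|Dw\|<1/2$;
\item
with at most $3m$ exceptions, every zero of $v+w$ is a fixed point of $F$ that belongs to none of the $S_i$.
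\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be the open $\eta^{1/2}$-neighborhood of $\bigcup S_i$. On $G$ we have $|J|,|\Delta|<4\tau$ and $|v|=O^*(\eta^{1/2})$. The characteristic polynomial of $DF$ is
$$
z(z-1)+(1-z)J+z\Delta.
$$
By Rouch\'e's theorem it has a root $\mu$ with $|\mu|<1/10$ and a root $\lambda$ with $|\lambda-1|<1/10$, and both are real. Let $e$ be a unit eigenvector for $\lambda$. It is a $C^3$ field defined up to sign. It spans the image of the projection $(DF-\mu\id)/(\lambda-\mu)$, whose norm is at least one, so its first two derivatives are $O^*(1)$.

\smallskip
{\em The curve.} Define $a=\det(v,e)$ and $\mathcal C=\{x\in G: a(x)=0\}$. The set $\mathcal C$ does not depend on the sign of $e$, and it contains every fixed point in $G$. From $\det(DF\xi,e)=\mu\det(\xi,e)$ we get, for unit vectors $\xi$,
\begin{equation}
\label{da}
Da\,\xi=(\mu-1)\det(\xi,e)+O^*(\eta^{1/2}).
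\end{equation}
So $\mathcal C$ is a one-dimensional $C^3$ submanifold of $G$, and its unit tangent is $\pm e+O^*(\eta^{1/2})$.

Take $x\in\bigcup S_i$ and use orthonormal coordinates centered at $x$, with horizontal axis along $e(x)$. Consider the square of side $\eta^{1/2}$ centered at $x$. By (\ref{da}), on this square the vertical derivative of $a$ has modulus at least $1/2$ and the horizontal one is $O^*(\eta^{1/2})$. Moreover $|a(x)|<\eta$ and $D^2a=O^*(1)$. Therefore:

\smallskip
\noindent
($*$) the part of $\mathcal C$ in this square is a single graph over the whole horizontal side, of height $O^*(\eta)$, slope $O^*(\eta^{1/2})$ and curvature $O^*(1)$.

\smallskip
Let $\pi(x)$ be the point where this graph meets the vertical axis. The map $\pi$ is continuous and fixes every fixed point of $F$ in its domain. Thus $I=\bigcup\pi(S_i)$ is a compact subset of $\mathcal C$ with at most $m$ components, and it contains all the fixed points lying in $\bigcup S_i$. On $I$ we have $|v|=O^*(\eta)$.

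\smallskip
{\em Cancelling along the curve.} Each component of $I$ is a point, an arc or a circle. If it contains at least two fixed points, choose in it an arc that contains all of them and whose ends are fixed points. Parametrize this arc by length, $\gamma:[0,\ell]\to\mathcal C$, and choose the sign of $e$ continuously along it. Then $v(\gamma(s))=g(s)\,e(\gamma(s))$, where $g=\langle v,e\rangle\circ\gamma$ satisfies
$$
|g|=O^*(\eta),\qquad |g'|\leq|\lambda-1|+O^*(\eta^{1/2})<1/9 .
$$
The function $g$ has finitely many zeros. Choose $s_0>0$ so small that it has none in $(0,s_0]\cup[\ell-s_0,\ell)$. Replace $g$ on $[s_0,\ell-s_0]$ by its linear interpolation, and round the two corners. We obtain a function $g+\phi$ with at most three zeros in $[0,\ell]$, where $\phi$ is $C^1$, has compact support in $(0,\ell)$, and satisfies $|\phi|=O^*(\eta)$ and $|\phi'|<1/4$.

\smallskip
{\em Extension to the plane.} Let $\nu$ be a unit normal along $\gamma$, and let $\rho=\eta^{3/4}$. By ($*$), the normal segments of radius $\rho$ at different points of $I$ are disjoint, lie in $G$, and meet $\mathcal C$ only at their centers. Hence
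$$
(s,u)\mapsto\gamma(s)+u\nu(s),\qquad |u|<\rho,
$$
gives coordinates on a tube around $\gamma$, and the tubes of different arcs are disjoint. The derivative of this map is within $O^*(\rho)$ of an isometry. Fix a smooth $\beta:\R\to[0,1]$ with support in $(-1,1)$ and $\beta(0)=1$. Define
$$
w=\phi(s)\,\beta(u/\rho)\,e
$$
in each tube, and $w=0$ elsewhere. Then $|w|=O^*(\eta)$ and $\|Dw\|\leq 1/4+O^*(\eta^{1/4})<1/2$.

In a tube $\det(v+w,e)=a$, so the zeros of $v+w$ there lie on $\gamma$ and are the zeros of $g+\phi$. Consequently $v+w$ has at most three zeros in each component of $I$. Its other zeros are outside the tubes, so they are fixed points of $F$ not in $I$. This proves (2).
\end{proof}

On a cluster of type (a) the map $F$ is locally invertible. There, any sufficiently small change in the displacement can be realized by precomposition, and this allows the classical merging of zeros of a vector field.

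\begin{prop}
\label{merge}
Assume that $\Fix(F)$ is covered by $N$ clusters. Then there is a $C^1$ map $h:W\to W$, equal to the identity outside a compact subset of $W$, such that $F\circ h$ has at most $3N$ fixed points.
\end{prop}
\begin{proof}
We first reduce to the case of finitely many fixed points. The inequalities in Definition \ref{cluster} are strict, so we can enlarge the clusters slightly and assume that their interiors cover the compact set $\Fix(F)$. Let $\chi:\R^2\to[0,1]$ be smooth, supported in the union of these interiors, and equal to one near $\Fix(F)$. Let $y_0$ be a small regular value of $v$. The zeros of $v-\chi y_0$ lie in the interior of $\{\chi=1\}$, so there are finitely many of them. The map $k_0=\id+\chi y_0$ is a diffeomorphism, and the fixed points of $F\circ k_0^{-1}$ are the images under $k_0$ of these zeros. For $y_0$ small enough, $F\circ k_0^{-1}$ satisfies the hypotheses with the same $\Lambda$ and the same clusters. We replace $F$ by this map.

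Apply Lemma \ref{typec} to the clusters of type (c), and put
$$
k=\id-w,\qquad v_1=v+w=F-k.
$$
Since $\|Dw\|<1/2$, the map $k$ is a diffeomorphism of the plane, and it preserves $W$. The field $v_1$ has finitely many zeros.

Let $V$ be the open $\eta$-neighborhood of the union of the clusters of type (a). It has no more components than there are such clusters. On $V$ we have $|J|>\tau/2$ and $|v_1|=O^*(\eta)$. In each component of $V$ choose a smooth closed disc $D$ whose interior contains all the zeros of $v_1$ in that component. Identify $D$ with the unit disc in such a way that these zeros have modulus less than $1/2$. In polar coordinates define
$$
v_2(t\omega)=\alpha(t)\,v_1(\varrho(t)\omega),\qquad 0\leq t\leq1,\quad |\omega|=1.
$$
Here $\varrho:[0,1]\to[1/2,1]$ and $\alpha:[0,1]\to[0,1]$ are smooth, $\varrho(t)=t$ and $\alpha(t)=1$ near $t=1$, and $\alpha$ vanishes only at $0$, where it is flat. Outside the discs put $v_2=v_1$. Then $v_2$ is $C^1$, has exactly one zero in each component of $V$, and $|v_2-v_1|=O^*(\eta)$.

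Let $y$ belong to one of the discs. As $DF(y)^{-1}=O^*(1)$, the inverse function theorem shows that $F$ is a diffeomorphism on the ball $B(y,\eta^{1/2})$. Its image contains a ball around $F(y)$ of radius $\Lambda^{-c}\eta^{1/2}$, for an absolute constant $c$. So there is a unique $h_1(y)\in B(y,\eta^{1/2})$ with
$$
F(h_1(y))=F(y)+v_2(y)-v_1(y).
$$
The map $h_1$ is $C^1$ and is the identity near the boundary of each disc. Extend it by the identity. Then $F\circ h_1-k=v_2$ on $W$. Therefore, for $h=h_1\circ k^{-1}$, the fixed points of $F\circ h$ are the images under $k$ of the zeros of $v_2$.

It remains to count these zeros. In $V$ there is at most one for each cluster of type (a). Outside $V$ they are zeros of $v_1$. Apart from at most three for each cluster of type (c), they are fixed points of $F$ in clusters of type (b), and Lemma \ref{typeb} applies.
\end{proof}

\section{Separation of periodic orbits.}
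\label{separation}

In this section $f$ is of class $C^r$, with $r\geq4$ finite, and $L=\max\|Df\|$. Note that $L^2\geq|d|>1$. By Lemma \ref{many} and Proposition \ref{merge}, many clusters are needed to cover $\Fix(f^n)$. We now show that few are needed inside each Bowen ball
$$
B_n(x,\epsilon)=\{y\ :\ |f^j(y)-f^j(x)|\leq\epsilon\ \mbox{ for }0\leq j\leq n\}.
$$

\subsection{The reparametrization argument.}

We use the following form of Yomdin's theorem (\cite{yom}, \cite{gro}, \cite{buz}). It is \cite[Lemma 2.3]{lmy}, applied to a fixed iterate of $f$ as in Section 4.1 of that paper.

\begin{prop}[Yomdin]
\label{yomdin}
For every $\gamma>0$ there are $\epsilon>0$ and $C>0$ with the following property. Each $B_n(x,\epsilon)$ is covered by the images of at most $Ce^{\gamma n}L^{2n/r}$ maps $\psi:[0,1]^2\to S^2$ of class $C^{r-1}$ such that, for $0\leq j\leq n$, the derivatives of $f^j\circ\psi$ up to order $r-1$ are bounded by $C$.
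\end{prop}

\begin{lemma}
\label{few}
There is an absolute constant $c_0$ with the following property. For every $\gamma>0$ there is $\epsilon>0$ such that, for all large $n$, some $C^1$ map $h:S^2\to S^2$ of degree one satisfies
$$
\#\Fix(f^n\circ h)\leq p_n(f,\epsilon)\,e^{2\gamma n}L^{c_0n/r}.
$$
\end{lemma}
\begin{proof}
Write $F=f^n$. Implied constants in $O(\cdot)$ may depend on $f$, $r$ and $\gamma$, but not on $n$.

\smallskip
{\em A chart.} Since $F$ is not homotopic to the identity, there is $x_0$ with $F(x_0)=-x_0$. The map $F-\id:S^2\to\R^3$ has Lipschitz constant at most $\ell=L^n+1$. Let
$$
W=\{x\in S^2\ :\ |F(x)-x|<1/(2\ell)\}.
$$
If $x\in W$, then both $x$ and $F(x)$ are at distance at least $1/\ell$ from $x_0$. Let $\sigma$ be the stereographic projection from $x_0$; we use it to regard $F|_W$ as a map of an open set of the plane.

By the chain rule, the first three derivatives of $f^n$ are $O(n^2L^{3n})$. Those of $\sigma^{-1}$ are bounded, and those of $\sigma$ are $O(\ell^4)$ on $W\cup F(W)$. So there is an absolute constant $\kappa$ such that, for large $n$, the setting of Subsection \ref{merging} applies with $\Lambda=L^{\kappa n}$. We also require $\Lambda\geq16\ell^2$. Then $W$ contains the closed planar $\Lambda^{-1}$-neighborhood of every point with $|F(x)-x|\leq1/(4\ell)$, because $\sigma^{-1}$ is $2$-Lipschitz. As before, $\eta=\Lambda^{-K}$.

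\smallskip
{\em Intrinsic versions of $J$ and $\Delta$.} Extend $f$ and $\sigma$ by making them constant on rays from the origin of $\R^3$. For $x\in S^2$ let
$$
M(x)=Df(f^{n-1}(x))\cdots Df(x),
$$
a $3\times3$ matrix. Let $\tilde J(x)$ be the sum of its principal $2\times 2$ minors, and put $\tilde\Delta=1-\tr M+\tilde J$. At $z=\sigma(x)$, the derivative of $F$ in the chart is
$$
D\sigma(F(x))\,M(x)\,D\sigma^{-1}(z).
$$
Replacing $D\sigma(F(x))$ by $D\sigma(x)$ changes this matrix by $O^*(|F(x)-x|)$. The new matrix has the same nonzero eigenvalues as $M(x)$. Indeed, $D\sigma^{-1}(z)D\sigma(x)$ is the orthogonal projection onto $T_xS^2$, and $M(x)$ vanishes on the normal line. Hence on $W$
\begin{equation}
\label{compare}
J=\tilde J+O^*(|F(x)-x|),\qquad \Delta=\tilde\Delta+O^*(|F(x)-x|).
\end{equation}

{\em The clusters.} Take $\epsilon$ from Proposition \ref{yomdin}. The Bowen balls centered at the points of a maximal $(n,\epsilon)$-separated subset of $\Fix(F)$ cover $\Fix(F)$. So $\Fix(F)$ is covered by the images of at most $p_n(f,\epsilon)\,Ce^{\gamma n}L^{2n/r}$ maps $\psi$ as in that proposition. Fix one of them and consider
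$$
u=(F\circ\psi-\psi,\ \tilde J\circ\psi,\ \tilde\Delta\circ\psi):[0,1]^2\to\R^3\times\R\times\R.
$$
The matrix $M\circ\psi$ is a product of $n$ factors of norm at most $L$, whose derivatives up to order $r-1$ are $O(1)$. By the Leibniz rule, the derivatives of $u$ of order $r-1$ are $O(n^rL^{2n})$, hence at most $L^{3n}$ for large $n$.

Divide $[0,1]^2$ into $O\big((L^{3n}\eta^{-2})^{2/(r-1)}\big)$ equal squares, so small that on each of them $u$ is within $\eta^2$ of a Taylor polynomial $(P_0,P_1,P_2)$ of degree $r-2$. In each square consider the three compact sets given by $|P_0|\leq\eta^2$ together with, respectively,
$$
|P_1|\geq2\tau;\qquad\quad |P_2|\geq2\tau;\qquad\quad |P_1|\leq2\tau\ \mbox{ and }\ |P_2|\leq2\tau .
$$
Their union contains every point of the square that $\psi$ sends to a fixed point. They are semialgebraic, so the number of their connected components is bounded in terms of $r$ alone \cite{bcr}.

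On the image under $\psi$ of such a component we have $|F(x)-x|\leq2\eta^2$. In the chart this gives $|v|=O^*(\eta^2)<\eta$. By (\ref{compare}), $J$ and $\Delta$ differ there from $P_1$ and $P_2$ by $O^*(\eta^2)<\tau$. So the image is a cluster, of type (a), (b) or (c) respectively.

Since $\eta^{-2}=L^{2K\kappa n}$ and $1/(r-1)\leq 2/r$, we have covered $\Fix(F)$ by
$$
O\big(p_n(f,\epsilon)\,e^{\gamma n}L^{c_0n/r}\big)
$$
clusters, where $c_0=14+8K\kappa$. Let $h$ be given by Proposition \ref{merge}, extended by the identity to $S^2$. The linear homotopy in the chart shows that it has degree one. Outside $W$ the map $F\circ h$ equals $F$ and has no fixed points. For large $n$ the remaining constant is absorbed by $e^{\gamma n}$.
\end{proof}

\subsection{Periodic entropy.}

\begin{thm}
\label{main}
Let $f:S^2\to S^2$ have degree $d$, with $|d|>1$. If $f$ is of class $C^\infty$, then
$$
\hlow(f)\geq\log|d|.
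$$
If $f$ is of class $C^r$, $r\geq4$, then $\hlow(f)\geq\log|d|-\frac{c_0}{r}\log\max\|Df\|$, where $c_0$ is an absolute constant.
\end{thm}
\begin{proof}
Given $\gamma>0$, take $\epsilon$ from Lemma \ref{few}. Together with Lemma \ref{many} it gives, for all large $n$,
$$
b|d|^n\leq p_n(f,\epsilon)\,e^{2\gamma n}L^{c_0n/r}.
$$
As $p_n(f,\epsilon)$ does not decrease when $\epsilon$ decreases, $\hlow(f)\geq\log|d|-2\gamma-\frac{c_0}{r}\log L$. Let $\gamma\to0$. In the $C^\infty$ case, also let $r\to\infty$.
\end{proof}

By a {\em periodic average} we mean a finite convex combination of invariant probabilities supported on periodic orbits.

\begin{clly}
\label{closure}
Let $f$ be of class $C^\infty$. There is a weak limit $\mu$ of periodic averages with $h_\mu(f)\geq\hup(f)$. In particular,
$$
\htop\big(f|_{\overline{\Per(f)}}\big)\geq\log|d|.
$$
\end{clly}
\begin{proof}
Fix $\epsilon>0$, and let $E_n\subset\Fix(f^n)$ be $(n,\epsilon)$-separated with $p_n(f,\epsilon)$ elements. The measures
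$$
\frac1{n\,\#E_n}\sum_{x\in E_n}\sum_{j=0}^{n-1}\delta_{f^j(x)}
$$
are periodic averages. By \cite[Lemma 4.5.2]{kh} they have an accumulation point $\mu_\epsilon$ whose entropy is at least $\limsup\frac1n\log p_n(f,\epsilon)$. Entropy is an upper semicontinuous function of the measure for $C^\infty$ maps (\cite{new}, \cite{buz}), so any accumulation point $\mu$ of $\mu_\epsilon$ as $\epsilon\to0$ will do. It is supported on $\overline{\Per(f)}$, and the last assertion follows from Theorem \ref{main}.
\end{proof}

Separation also distinguishes the points of least period $n$ from those of smaller period, even when the latter are infinite in number.

\begin{clly}
\label{periods}
Let $f$ be of class $C^\infty$, and let $q\geq2$ be an integer such that $\htop(f)<q\log|d|$. Every large integer with no prime factor smaller than $q$ is the least period of an orbit of $f$. In particular, every large prime is a least period, and so is every large integer if $\htop(f)<2\log|d|$.
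\end{clly}
\begin{proof}
Choose $\gamma>0$ with $(\htop(f)+\gamma)/q<\log|d|-\gamma$. By Theorem \ref{main} there is $\epsilon>0$ such that, for large $n$, $\Fix(f^n)$ contains an $(n,\epsilon)$-separated set $E_n$ with at least $|d|^ne^{-\gamma n}$ points. The points of $E_n$ of least period $m$ form an $(m,\epsilon)$-separated set. So there are at most $Ce^{(\htop(f)+\gamma)m}$ of them, with $C$ independent of $m$ and $n$. If $n$ has no prime factor smaller than $q$, its proper divisors are at most $n/q$. For large $n$ they cannot account for all of $E_n$.
\end{proof}

Definition \ref{hper} makes sense on any closed surface. The sphere was the one orientable case in which the next inequality does not follow from Nielsen theory. We denote the Lefschetz number by $\mathcal L$.

\begin{clly}
\label{surfaces}
Every $C^\infty$ self-map $f$ of a closed connected orientable surface satisfies
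$$
\hup(f)\geq\limsup_{n\to\infty}\frac1n\log|\mathcal L(f^n)|.
$$
\end{clly}
\begin{proof}
On the sphere $\mathcal L(f^n)=1+d^n$. For $|d|>1$ use Theorem \ref{main}, and for $|d|\leq1$ use the Lefschetz theorem.

On other surfaces, let $\epsilon$ be small. If the orbits of $x,y\in\Fix(f^n)$ stay $\epsilon$-close, then the short arc from $x$ to $y$ is homotopic to its image under $f^n$ with fixed ends. So $p_n(f,\epsilon)$ is at least the Nielsen number $N(f^n)$. On the torus $N=|\mathcal L|$ \cite{bbpt}. If the Euler characteristic $\chi$ is negative, then $|\mathcal L-\chi|\leq2N-2\chi$ \cite{jiang}. Finally, $N\geq1$ whenever $\mathcal L\neq0$.
\end{proof}

\section{Branched coverings.}
\label{coverings}

A $C^\infty$ branched covering is a $C^\infty$ map which is topologically a branched covering. Its derivative may be singular on a large set, but every point has at most $|d|$ preimages.

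We need two results about an ergodic invariant probability $\mu$ of a $C^{1+\alpha}$ map $f$ of a closed manifold. Both allow critical points, and Lyapunov exponents equal to $-\infty$.

\begin{enumerate}
\item
(Liao and Wang \cite{lw}.) We have $h_\mu(f)\leq F_\mu(f)+\sum_i\max\{0,-\lambda_i\}$, where the $\lambda_i$ are the Lyapunov exponents. The folding entropy $F_\mu(f)$ is the average entropy of the conditional measures of $\mu$ on the fibers $f^{-1}(x)$.
\item
(Chung \cite{chu}.) If $h_\mu(f)>0$ and no exponent is zero, then $h_\mu(f)$ is approximated by the entropy of horseshoes. In particular, for each $\gamma>0$ there are $m\geq1$ and a compact $f^m$-invariant set on which $f^m$ is a factor of a full shift and has entropy greater than $m(h_\mu(f)-\gamma)$.
\end{enumerate}

These handle measures of entropy greater than $\log|d|$, which are known to be of saddle type (see \cite{ghe} for local diffeomorphisms). The remaining case $\htop(f)=\log|d|$ is where Theorem \ref{main} is needed.

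\begin{thm}
\label{katok}
Let $f$ be a $C^\infty$ branched covering of the sphere of degree $d$, with $|d|>1$. Then
$$
\hup(f)=\htop\big(f|_{\overline{\Per(f)}}\big)=\htop(f),
$$
and some measure of maximal entropy is a weak limit of periodic averages. If $\htop(f)=\log|d|$, then also $\hlow(f)=\htop(f)$.
\end{thm}
\begin{proof}
By Theorem \ref{main}, $\log|d|\leq\hlow(f)\leq\hup(f)\leq\htop(f)$. This settles the equalities when $\htop(f)=\log|d|$.

Otherwise, let $\mu$ be ergodic with $h_\mu(f)>\log|d|$. By Ruelle's inequality \cite{rue} it has a positive exponent. The fibers of $f$ have at most $|d|$ points, so $F_\mu(f)\leq\log|d|$, and (1) shows that the other exponent is negative. Thus (2) applies. Let $\Gamma$ be the set it provides and $g=f^m|_\Gamma$.

Given $\epsilon>0$, choose $k$ such that two sequences of the shift that agree at the positions $-k,\ldots,k$ project to points at distance less than $\epsilon/3$. Take an $(n,\epsilon)$-separated set for $g$ and lift each of its points to the shift. Replace each lift by the sequence of period $n+2k$ that agrees with it at the positions $-k,\ldots,n+k-1$. The projections are fixed by $g^{n+2k}$ and are $(n,\epsilon/3)$-separated for $g$. Hence $p_{m(n+2k)}(f,\epsilon/3)$ is at least the cardinality of the set we started with. It follows that
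$$
\hup(f)\geq \htop(g)/m>h_\mu(f)-\gamma.
$$
The variational principle now gives $\hup(f)=\htop(f)$. In both cases the assertion about measures follows from Corollary \ref{closure}.
\end{proof}

The first example shows that Theorem \ref{katok} cannot be obtained from hyperbolic measures alone. The second answers question (3). In both, $d\geq2$ and the sphere is $\C\cup\{\infty\}$.

\medskip
\noindent
{\bf Example 1.} A $C^\infty$ branched covering with no hyperbolic measure of positive entropy.\\
Let $\varphi$ be an increasing $C^\infty$ diffeomorphism of $\R$ with $\varphi(t)=t+t^3$ near $0$, $\varphi(t)=dt$ for large $|t|$, and $|\varphi(t)|>|t|$ for $t\neq0$. Put $f(e^{t+i\theta})=e^{\varphi(t)+id\theta}$. This map equals $z^d$ near $0$ and $\infty$, and these two points attract every orbit off the unit circle. On the circle the exponents are $\log d$ and $0$.

\medskip
\noindent
{\bf Example 2.} A $C^\infty$ map with $\hup(f)=\log d$ and arbitrarily large entropy.\\
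Let $\varphi:[0,1/4]\to[0,1/4]$ be a $C^\infty$ map of large entropy that vanishes near both ends, and let $\alpha$ be irrational. Let $\beta:[1/4,\infty)\to[0,1]$ be smooth, zero near $1/4$, and equal to one on $[1/2,\infty)$. For $z=te^{i\theta}$ define
$$
f(z)=\varphi(t)e^{i(\theta+2\pi\alpha)}\ \mbox{ if }t\leq1/4,\qquad f(z)=\beta(t)z^d\ \mbox{ if }t\geq1/4.
$$
Then $f$ has degree $d$, and its entropy is at least that of $\varphi$. Its periodic points are $0$, $\infty$, and those of $z^d$ on the unit circle.

\section{Some final comments and questions.}

The theorems of Misiurewicz and Przytycki and of Myszkowski hold for $C^1$ maps, while we reach the value $\log|d|$ only in class $C^\infty$. The loss in finite smoothness comes entirely from the number of clusters needed in a Bowen ball. We do not know whether this loss is real. Can a $C^r$ map of the sphere have $\hup(f)<\log|d|$? Can a $C^r$ branched covering?

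Corollary \ref{periods} may miss integers with a small prime factor, because orbits of smaller period could be too numerous to be discarded. Does every $C^\infty$ map of the sphere with $|d|>1$ have orbits of all sufficiently large least periods?

Finally, the map in Example 2 has entropy which is invisible to periodic orbits, and this entropy sits on a set with an irrational rotation as a factor. The same happens for the covering of the torus mentioned in the introduction. It would be interesting to know how far such examples describe all $C^\infty$ surface maps with $\hup(f)<\htop(f)$.

\begin{thebibliography}{BBPT}

\bibitem[BCR]{bcr} J. Bochnak, M. Coste, M.-F. Roy. {\em Real algebraic geometry.} Springer, 1998.

\bibitem[BBPT]{bbpt} R. Brooks, R. Brown, J. Pak, D. Taylor. {\em Nielsen numbers of maps of tori.} Proc. Amer. Math. Soc. 52 (1975), 398--400.

\bibitem[Bur]{bur} D. Burguet. {\em Periodic expansiveness of smooth surface diffeomorphisms and applications.} J. Eur. Math. Soc. 22 (2020), 413--454.

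\bibitem[Buz]{buz} J. Buzzi. {\em Intrinsic ergodicity of smooth interval maps.} Israel J. Math. 100 (1997), 125--161.

\bibitem[Ch]{chu} Y. M. Chung. {\em Shadowing property of non-invertible maps with hyperbolic measures.} Tokyo J. Math. 22 (1999), 145--166.

\bibitem[Gh]{ghe} M. Ghezal. {\em Finiteness of measures of maximal entropy for smooth saddle surface endomorphisms.} arXiv:2511.12345.

\bibitem[Gi]{gil} P. M. Gilmer. {\em Configurations of surfaces in 4-manifolds.} Trans. Amer. Math. Soc. 264 (1981), 353--380.

\bibitem[Gr]{gro} M. Gromov. {\em Entropy, homology and semialgebraic geometry.} Ast\'erisque 145--146 (1987), 225--240.

\bibitem[IPRX]{iprx} J. Iglesias, A. Portela, A. Rovella, J. Xavier. {\em Dynamics of covering maps of the annulus I: semiconjugacies.} Math. Z. 284 (2016); arXiv:1402.2317.

\bibitem[J]{jiang} B. Jiang. {\em Bounds for fixed points on surfaces.} Math. Ann. 311 (1998), 467--479.

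\bibitem[Kal]{kal} V. Kaloshin. {\em Generic diffeomorphisms with superexponential growth of number of periodic orbits.} Comm. Math. Phys. 211 (2000), 253--271.

\bibitem[Kat]{kat} A. Katok. {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.} Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[KH]{kh} A. Katok, B. Hasselblatt. {\em Introduction to the modern theory of dynamical systems.} Cambridge University Press, 1995.

\bibitem[LW]{lw} G. Liao, S. Wang. {\em Ruelle inequality of folding type for $C^{1+\alpha}$ maps.} Math. Z. 290 (2018), 509--519.

\bibitem[LMY]{lmy} C. Luo, X. Ma, D. Yang. {\em Growth rate of $\chi$-hyperbolic periodic points of $C^\infty$ maps in arbitrary dimensions.} arXiv:2612.32928.

\bibitem[MP]{mp} M. Misiurewicz, F. Przytycki. {\em Topological entropy and degree of smooth mappings.} Bull. Acad. Polon. Sci. 25 (1977), 573--574.

\bibitem[My]{my} A. Myszkowski. {\em A proof of Shub's growth rate conjecture on the two-sphere.} arXiv:2612.31629.

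\bibitem[N]{new} S. Newhouse. {\em Continuity properties of entropy.} Ann. of Math. 129 (1989), 215--235.

\bibitem[PS]{ps} C. Pugh, M. Shub. {\em Periodic points on the 2-sphere.} Discrete Contin. Dyn. Syst. 34 (2014), 1171--1182.

\bibitem[R]{rue} D. Ruelle. {\em An inequality for the entropy of differentiable maps.} Bol. Soc. Brasil. Mat. 9 (1978), 83--87.

\bibitem[SS]{ss} M. Shub, D. Sullivan. {\em A remark on the Lefschetz fixed point formula for differentiable maps.} Topology 13 (1974), 189--191.

\bibitem[X]{xav} J. Xavier. {\em A survey on the growth rate inequality for sphere endomorphisms.} Commun. Math. 34 (2026), no. 2, Paper 11.

\bibitem[Y]{yom} Y. Yomdin. {\em Volume growth and entropy.} Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}

\end{document}
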